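\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bu}{\mathbf{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Log-concavity of weight multiplicities in all directions]
{Log-concavity of weight multiplicities in all directions and a linear
form of a theorem of Pl\"unnecke}
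\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the weight multiplicities of every simple $\lie{sl}_n$-module
with finite-dimensional weight spaces, and of every generalized Verma module,
are log-concave along every line in the weight diagram. In particular, Kostka
numbers satisfy $K_{\lambda\mu}K_{\lambda\nu}\le K_{\lambda,(\mu+\nu)/2}^2$
whenever $(\mu+\nu)/2$ is integral. This inequality was known asymptotically,
and along root directions by a theorem of Huh, Matherne, M\'esz\'aros and
St.~Dizier. For any other semisimple Lie algebra we prove log-concavity along
an explicit sublattice of finite index, which does not depend on the module.

The same results hold for restricted simple modules in every positive
characteristic, and for simple modules over Takiff algebras and quantum groups.
All of them follow from one inequality for simple graded modules over almost
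commutative algebras. Its proof combines a semistable degeneration with an
argument from additive combinatorics, and uses no character formula.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the way in which the multiplicities of a representation
$V$ of a semisimple Lie algebra are distributed over the convex hull of its
weights. The hull itself is well understood. Khare and Ridenour \cite{KR}
showed that for a generalized Verma module it is a polyhedron, and classified
its faces. Dhillon and Khare \cite{DhK} determined the weights of all simple
highest weight modules. These results say that the support of the function
$m_V(\mu)=\dim V_\mu$ is convex. A much stronger form of convexity would be
that the function $m_V$ is log-concave:
\begin{equation}\label{Emain}
m_V(\mu-\gamma)\,m_V(\mu+\gamma)\le m_V(\mu)^2
\qquad\text{for all $\mu$ and all $\gamma$ in the root lattice.}
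\end{equation}
We prove \eqref{Emain} for all simple weight modules and all generalized Verma
modules over $\lie{sl}_n$, and for all restricted simple modules of $SL_n$ in
positive characteristic. The inequality can fail in other types. There we
prove it for $\gamma$ in a fixed sublattice of finite index, which for the
orthogonal and symplectic algebras is $2\Z^n$.

The expectation that multiplicities in an irreducible representation should be
log-concave is due to Okounkov \cite{Ok2}, who proved it in the classical
limit \cite{Ok1}. His exact conjecture for Littlewood--Richardson coefficients
contains \eqref{Emain} for finite-dimensional simple $\lie{sl}_n$-modules, but
it is false in general \cite{CDW}. Huh, Matherne, M\'esz\'aros and St.~Dizier
\cite{HMMS} proved \eqref{Emain} for these modules and for Verma modules
\emph{when $\gamma$ is a root}, and conjectured the root case for all simple
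modules of integral highest weight. The root case was extended to generalized
Verma modules in \cite{KMS}, and to skew Kostka numbers in \cite{Ng,Zh}. These
papers use Lorentzian polynomials \cite{BH}, and the Lorentzian property does
not imply log-concavity in other directions (see Section~\ref{Slimits}).
Recently Leake and Mohammadi Yekta \cite{LM} proved that unimodular vector
partition functions are log-concave along all lines, by counting pairs of
lattice points. This gives \eqref{Emain} for Verma modules over $\lie{sl}_n$.

Our proof uses only that $V$ is simple and that the enveloping algebra has a
commutative associated graded algebra. We degenerate $V$ to a module over the
latter, choosing the degeneration as in Langton's semistable reduction
\cite{Lan}. To the resulting commuting operators we apply the argument by
which Petridis \cite{Pet} proved Pl\"unnecke's inequality for sumsets. The
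characters of the modules play no role, so the method applies equally where
they are not known.

\subsection*{Organization}
Section~\ref{S2} states the results for complex semisimple Lie algebras. In
Section~\ref{S3} we state the general inequality, with a necessary and
sufficient condition for its validity, and list its consequences for algebraic
groups, Takiff algebras, quantum groups, Yangians and Lie superalgebras. The
general inequality is proved in Section~\ref{S4}. In Section~\ref{S5} we check
its hypothesis for root systems and deduce the remaining theorems.

\section{Results on complex semisimple Lie algebras}\label{S2}

We write $\Z_+$ and $\R_+$ for the nonnegative integers and real numbers.

\subsection{}
Let $\lie g$ be a complex semisimple Lie algebra, with Cartan subalgebra
$\lie h$, root system $\Phi$, root lattice $Q$, and simple roots indexed by
$I$. The enveloping algebra of a Lie algebra $\lie a$ is denoted $\bu(\lie a)$.
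In this paper a \emph{weight module} is a module
$V=\bigoplus_{\mu\in\lie h^*}V_\mu$ \emph{whose weight spaces are
finite-dimensional}. We put $m_V(\mu)=\dim V_\mu$.

For $J\subset I$ let $\lie g=\lie u_J^-\oplus\lie m_J\oplus\lie u_J^+$ be the
parabolic decomposition, with Levi subalgebra $\lie m_J\supset\lie h$. If
$\lambda\in\lie h^*$ is dominant integral for $\lie m_J$, let $V_J(\lambda)$
be the finite-dimensional simple $\lie m_J$-module of highest weight $\lambda$.
The \emph{generalized Verma module} $M(\lambda,J)$ is induced from the module
$V_J(\lambda)$ over $\lie m_J\oplus\lie u_J^+$. As an $\lie h$-module,
\begin{equation}\label{Egvm}
M(\lambda,J)\cong\Sym(\lie u_J^-)\otimes V_J(\lambda).
\end{equation}

\begin{defn}
The function $m_V$ is \emph{log-concave along} $\gamma\in Q$ if
\[
m_V(\mu)^b\,m_V(\mu+(a+b)\gamma)^a\le m_V(\mu+a\gamma)^{a+b}
\]
for all $\mu$ and all integers $a,b\ge1$. Equivalently, each sequence
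$(m_V(\mu+k\gamma))_{k\in\Z}$ is log-concave and has no internal zeros.
\end{defn}

Log-concavity along every $\gamma\in Q$ is log-concavity on each coset of $Q$
in the sense of \cite[Definition~1]{Ok2}.

\subsection{}\label{StypeA}
For $\lie{sl}_n$ we have $\Phi=\{\eps_i-\eps_j:i\ne j\}\subset\Z^n$, and $Q$
consists of the integer vectors with coordinate sum zero. Our main result is
the following.

\begin{theorem}\label{T1}
Let $V$ be a simple weight module, or a generalized Verma module, over
$\lie{sl}_n(\C)$.
\begin{enumerate}[\rm(i)]
\item The function $m_V$ is log-concave along every $\gamma\in Q$.
\item Fix $i$, and let $\gamma,\delta\in\sum_{j\ne i}\Z_+(\eps_j-\eps_i)$.
Then for all $\mu$,
\[
m_V(\mu)\,m_V(\mu+\gamma+\delta)\le m_V(\mu+\gamma)\,m_V(\mu+\delta).
\]
\end{enumerate}
\end{theorem}

The theorem covers simple highest weight modules with arbitrary highest weight,
and also simple modules with no highest weight, such as the cuspidal ones.
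By (ii), $\log m_V$ is a submodular function of any $n-1$ of the coordinates on
a coset of $Q$.

For $\mu\in\Z^n$, let $K_{\lambda/\kappa,\mu}$ be the number of semistandard
tableaux of skew shape $\lambda/\kappa$ and content $\mu$. For
$\kappa=\emptyset$ this is the Kostka number $K_{\lambda\mu}$.

\begin{cor}
If $\mu,\nu\in\Z^n$, $0<t<1$ and $t\mu+(1-t)\nu\in\Z^n$, then
\[
K_{\lambda/\kappa,\,t\mu+(1-t)\nu}\ \ge\
(K_{\lambda/\kappa,\mu})^{t}\,(K_{\lambda/\kappa,\nu})^{1-t}.
\]
\end{cor}

\subsection{}
Theorem~\ref{T1}(i) does not hold in every type. As observed in \cite{HMMS},
the $14$-dimensional simple $\lie{sp}_4$-module is a counterexample: its
multiplicities on a short root string through $0$ are $1,1,2,1,1$. So the
steps $\gamma$ have to be restricted.

Let $D$ be the least positive integer such that $D(Q\cap\R T)\subset\Z T$ for
every linearly independent set $T\subset\Phi$. For irreducible $\Phi$, define
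\[
Q^\flat=\begin{cases}
Q&\text{in type $A$,}\\
2\Z^n&\text{in types $B_n$ $(n\ge3)$, $C_n$ $(n\ge2)$, $D_n$ $(n\ge4)$,}\\
D|\Phi|\,Q&\text{in the exceptional types.}
\end{cases}
\]
The second line refers to the usual coordinates, in which the roots are among
$\pm\eps_i\pm\eps_j$, $\pm\eps_i$, $\pm2\eps_i$. For reducible $\Phi$, take the
direct sum over the components. Then $Q^\flat$ has finite index in $Q$.

\begin{theorem}\label{T2}
Let $V$ be a simple weight module, or a generalized Verma module, over a
complex semisimple Lie algebra. Then $m_V$ is log-concave along every
$\gamma\in Q^\flat$.
\end{theorem}

In type $C_n$, the lattice $Q^\flat$ is spanned by the long roots. For
$\lie{sp}_4$ it has index two in $Q$, so by the example above it cannot be
enlarged. We have not tried to optimize $Q^\flat$ in the exceptional types.

\section{Results on almost commutative algebras}\label{S3}

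\subsection{}\label{Sdef}
In this subsection and in Section~\ref{S4}, $\F$ is an algebraically closed
field of any characteristic, $Q$ is any abelian group, and $\Phi=-\Phi$ is any
subset of $Q$. We need two notions, one algebraic and one combinatorial.

\begin{defn}\hfill
\begin{enumerate}[\rm(i)]
\item Let $A=\bigoplus_{\beta\in Q}A_\beta$ be a graded associative
$\F$-algebra with $1$; we call $\beta$ the \emph{weight}. We say that $A$ is a
\emph{$\Phi$-algebra} if it has generators $x_s$, homogeneous with weights in
$\Phi\cup\{0\}$, and there are \emph{degrees} $d_s\in\Z_+$ and scalars
$q_{st}\in\F^\times$ such that
\begin{equation}\label{Ecomm}
x_sx_t-q_{st}\,x_tx_s\in F_{d_s+d_t-1}A\qquad\text{for all }s,t.
\end{equation}
Here $F_aA$ is the span of the words in the generators of total degree at most
$a$. The set of generators may be infinite.

\item A pair $(\gamma,\delta)\in Q\times Q$ is \emph{$\Phi$-split} if every
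finite family of elements of $\Phi$ (repetitions allowed) with sum
$\gamma+\delta$ has a subfamily with sum $\gamma$.
\end{enumerate}
\end{defn}

A \emph{simple graded module} over $A$ is a nonzero graded module
$V=\bigoplus_{\mu\in Q}V_\mu$, with all $m_V(\mu)=\dim V_\mu$ finite, whose
only graded submodules are $0$ and $V$. We also allow gradings by a coset of
$Q$ in a larger group, since these become $Q$-gradings after a translation.

\begin{theorem}\label{T3}
The following are equivalent for $\gamma,\delta\in Q$:
\begin{enumerate}[\rm(i)]
\item The pair $(\gamma,\delta)$ is $\Phi$-split.
\item For every $\Phi$-algebra $A$, every simple graded $A$-module $V$, and
every $\mu$,
\begin{equation}\label{Efour}
m_V(\mu)\,m_V(\mu+\gamma+\delta)\le m_V(\mu+\gamma)\,m_V(\mu+\delta).
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{}
Now let $\Phi$ be the root system of $\lie g$ again. Theorem~\ref{T3} applies
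to many algebras other than $\bu(\lie g)$.

\begin{theorem}\label{T4}
The conclusion of Theorem~\ref{T2}, and in type $A_{n-1}$ both conclusions of
Theorem~\ref{T1}, hold for the following modules:
\begin{enumerate}[\rm(i)]
\item the simple modules $L(\lambda)$ with $p$-restricted highest weight, over
the simply connected semisimple group with root system $\Phi$, over an
algebraically closed field of any characteristic $p>0$;
\item the simple weight modules over $\lie g\otimes B$, for any commutative
unital $\C$-algebra $B$, with weights taken with respect to $\lie h\otimes1$;
\item the simple graded modules over the quantum group $U_q(\lie g)$ in the
form of De Concini and Kac, for $q\in\C^\times$ with $q^4\ne1$ and $q^6\ne1$.
\end{enumerate}
Both conclusions of Theorem~\ref{T1} also hold for:
\begin{enumerate}[\rm(i)]\setcounter{enumi}{3}
\item the finite-dimensional simple modules over the Yangian $Y(\lie{gl}_n)$;
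\item the simple weight supermodules over the complex Lie superalgebras
$\lie{gl}(r|n-r)$ and $\lie q(n)$.
\end{enumerate}
\end{theorem}

Part (ii) includes the Takiff algebras, where $B=\C[t]/(t^k)$. With $B=\C^k$
it includes all tensor products of finite-dimensional simple $\lie g$-modules.
Part (iii) allows roots of unity. In type $A$, the absence of internal zeros
along root strings in (i) amounts to Suprunenko's theorem \cite{Sup} that
$L(\lambda)$ has the same set of weights as in characteristic zero. The
hypothesis on $\lambda$ is needed, since the $SL_2$-module $L(p)$ has only the
weights $\pm p$.

\section{Filtrations and Pl\"unnecke's inequality}\label{S4}

In this section we prove Theorem~\ref{T3}. Fix a $\Phi$-algebra $A$, and let
$R=\gr A=\bigoplus_a F_aA/F_{a-1}A$. This algebra is graded by weight and by
degree. We write $R_\beta$ for its part of weight $\beta$, in all degrees. It is
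spanned by the \emph{monomials} of weight $\beta$, that is, by products of the
symbols $\bar x_s\in F_{d_s}A/F_{d_s-1}A$. By \eqref{Ecomm}, any two monomials
commute up to a nonzero scalar. Therefore
\begin{equation}\label{Enormal}
cR_\beta=R_\beta c\qquad\text{for every monomial $c$ and every $\beta\in Q$.}
\end{equation}
Reordering the factors of a monomial also shows that
\begin{equation}\label{Esplit}
R_{\gamma+\delta}=R_\delta R_\gamma\qquad
\text{if $(\gamma,\delta)$ is $\Phi$-split.}
\end{equation}
Here and below, a product of subspaces means the span of the products of their
elements. If $W$ is an $R$-module graded by weight and degree, a subspace of
$W_\mu$ is called \emph{homogeneous} if it is graded by degree.

\subsection{}\label{Sburn}
Simplicity will be used in the following form.

\begin{lem}
A nonzero graded $A$-module $V$ with finite-dimensional components is a simple
graded module if and only if $A_{\nu-\mu}\to\Hom(V_\mu,V_\nu)$ is surjective
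for all $\mu,\nu$.
\end{lem}

\begin{proof}
If these maps are surjective, every nonzero weight vector generates $V$.
Conversely, let $V$ be a simple graded module, and let $V_\mu,V_\nu\ne0$. For
$0\ne v\in V_\mu$ we have $Av=V$, so $A_{\nu-\mu}v=V_\nu$. In particular, every
nonzero component of $V$ is a simple $A_0$-module. By Burnside's theorem, $A_0$
maps onto $\End V_\mu$, and also onto $\End V_\nu$. The image of $A_{\nu-\mu}$
is thus a nonzero sub-bimodule of $\Hom(V_\mu,V_\nu)$ over these two matrix
algebras, so it is the whole space.
\end{proof}

\subsection{}\label{Sdegen}
An associated graded module of $V$ is usually far from simple. We show that
it can nevertheless be made semistable with respect to two given weights. The
elementary modification in the proof is the one used by Langton \cite{Lan} for
families of sheaves.

\begin{prop}
Let $V$ be a simple graded $A$-module with $V_\mu\ne0$ and $V_\nu\ne0$. There
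is an $R$-module $W$, graded by weight and degree, such that
$\dim W_\xi=\dim V_\xi$ for all $\xi$, and
\begin{equation}\label{Ess}
\frac{\dim R_{\nu-\mu}X}{\dim W_\nu}\ \ge\ \frac{\dim X}{\dim W_\mu}
\qquad\text{for every homogeneous subspace }X\subset W_\mu.
\end{equation}
\end{prop}

\begin{proof}
By a filtration $G$ of a finite-dimensional space $E\ne0$ we mean an increasing
chain of subspaces $(G_j)_{j\in\Z}$ with $G_j=0$ for $j\ll0$ and $G_j=E$ for
$j\gg0$. Its \emph{mean degree} is
\[
e(G)=\frac1{\dim E}\sum_j j\,\dim(G_j/G_{j-1}).
\]
If $G_j\subset G'_j$ for all $j$, summation by parts gives
\begin{equation}\label{Emean}
e(G)-e(G')=\frac1{\dim E}\sum_j\dim(G'_j/G_j).
\end{equation}

Given a filtration $G$ of $V_\mu$, define graded subspaces of $V$ by
\[
\widehat G_j=\sum_{a\ge0}F_aA\cdot G_{j-a}.
\]
They increase with $j$, vanish for $j\ll0$, and satisfy
$F_aA\cdot\widehat G_j\subset\widehat G_{j+a}$. Their union is $AV_\mu=V$. So
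they induce a filtration $\widehat G|_\xi$ on each nonzero $V_\xi$. Put
\[
h(G)=e(\widehat G|_\nu)-e(G).
\]

We first show that $h$ attains a maximum. By Lemma~\ref{Sburn}, there is an
integer $N$ such that $F_NA\cap A_{\nu-\mu}$ maps onto $\Hom(V_\mu,V_\nu)$.
Given $G$, let $j_0$ be least with $G_{j_0}\ne0$. Then $e(G)\ge j_0$, and
$V_\nu\subset F_NA\cdot G_{j_0}\subset\widehat G_{j_0+N}$. Hence $h(G)\le N$
for all $G$. Since $h(G)\dim V_\mu\dim V_\nu$ is an integer, some $G$ maximizes
$h$. Fix such a $G$, and set
\[
W=\bigoplus_j\widehat G_j/\widehat G_{j-1}.
\]
This is an $R$-module with $\dim W_\xi=\dim V_\xi$ for all $\xi$.

Next, the filtration $H=\widehat G|_\mu$ satisfies $G_j\subset H_j$ and
$\widehat H=\widehat G$. If $H\ne G$, then $h(H)>h(G)$ by \eqref{Emean}, which
is impossible. Thus $H=G$, and $W_\mu=\bigoplus_jG_j/G_{j-1}$.

Now let $X=\bigoplus_jX_j\subset W_\mu$, with $X_j\subset G_j/G_{j-1}$. Let
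$G'_j$ be the preimage of $X_{j+1}$ in $G_{j+1}$. Then
$G_j\subset G'_j\subset G_{j+1}$, so $G'$ is a filtration of $V_\mu$, and
$\widehat G_j\subset\widehat{G'}_j\subset\widehat G_{j+1}$. By the definition
of the action of $R$ on $W$,
\[
\widehat{G'}_j/\widehat G_j=\sum_{a\ge0}(F_aA/F_{a-1}A)\cdot X_{j+1-a},
\]
which is the part of degree $j+1$ of $RX$. Applying \eqref{Emean} to $V_\mu$
and to $V_\nu$, we obtain
\[
h(G')-h(G)=\frac{\dim X}{\dim V_\mu}-\frac{\dim R_{\nu-\mu}X}{\dim V_\nu}.
\]
The left side is at most $0$ by the choice of $G$. This proves \eqref{Ess}.
\end{proof}

\subsection{}\label{Spl}
The next proposition gives a bound in the opposite direction, and holds for
every $R$-module. The proof adapts Petridis's argument for sumsets \cite{Pet}.
A linear version of that argument, for invertible operators, was given by
Lecouvey \cite{Lec}. Our operators may have kernels.

\begin{prop}
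Let $W$ be an $R$-module, graded by weight and degree, with all $W_\xi$
finite-dimensional. Suppose $W_\mu\ne0$, and let $\gamma,\delta\in Q$. Then
there is a nonzero homogeneous subspace $X\subset W_\mu$ such that
\[
\frac{\dim R_\delta R_\gamma X}{\dim X}\ \le\
\frac{4\,\dim W_{\mu+\gamma}\,\dim W_{\mu+\delta}}{(\dim W_\mu)^2}.
\]
\end{prop}

\begin{proof}
Put $a=\dim W_{\mu+\delta}$ and $b=\dim W_{\mu+\gamma}$. By \eqref{Enormal},
$R_\delta R_\gamma=R_\gamma R_\delta$. If $ab=0$, this space annihilates
$W_\mu$, and we take $X=W_\mu$. So assume that $a,b>0$. For homogeneous
$Y\subset W_\mu$, set
\[
\varphi(Y)=a\dim R_\gamma Y+b\dim R_\delta Y.
\]
The ratio $\varphi(Y)/\dim Y$ takes finitely many values on nonzero $Y$. Let
$K$ be the least, and suppose it is attained at $X$. Comparing with $Y=W_\mu$
gives $K\le2ab/\dim W_\mu$. For every homogeneous $Y\subset X$, including
$Y=0$, we have
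\begin{equation}\label{Emin}
a(\dim R_\gamma X-\dim R_\gamma Y)\le\varphi(X)-\varphi(Y)\le K(\dim X-\dim Y).
\end{equation}

The weight spaces of $W$ are finite-dimensional, so there are monomials
$c_1,\dots,c_\ell$ of weight $\delta$ whose span $C_\ell$ satisfies
$C_\ell X=R_\delta X$ and $C_\ell R_\gamma X=R_\delta R_\gamma X$. Let $C_i$ be
the span of $c_1,\dots,c_i$, with $C_0=0$. For a finite-dimensional subspace
$Z\subset W$, multiplication by $c_i$ maps $Z$ onto $C_iZ/C_{i-1}Z$. Hence
\begin{equation}\label{Estep}
\dim C_iZ-\dim C_{i-1}Z=\dim Z-\dim\{z\in Z:c_iz\in C_{i-1}Z\}.
\end{equation}
Let $Y_i=\{x\in X:c_ix\in C_{i-1}X\}$. This subspace is homogeneous, because
$X$ and the monomials are. By \eqref{Enormal},
\[
c_iR_\gamma Y_i=R_\gamma c_iY_i\subset R_\gamma C_{i-1}X=C_{i-1}R_\gamma X.
\]
Now use \eqref{Estep} for $Z=R_\gamma X$, then \eqref{Emin} for $Y=Y_i$, and
then \eqref{Estep} for $Z=X$:
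\begin{align*}
a(\dim C_iR_\gamma X-\dim C_{i-1}R_\gamma X)
&\le a(\dim R_\gamma X-\dim R_\gamma Y_i)\\
&\le K(\dim X-\dim Y_i)\\
&=K(\dim C_iX-\dim C_{i-1}X).
\end{align*}
Summing over $i$ gives $a\dim R_\delta R_\gamma X\le K\dim R_\delta X$. Also
$b\dim R_\delta X\le\varphi(X)=K\dim X$. Therefore
\[
\frac{\dim R_\delta R_\gamma X}{\dim X}\le\frac{K^2}{ab}
\le\frac{4ab}{(\dim W_\mu)^2}.\qedhere
\]
\end{proof}

\subsection{}
The two propositions give \eqref{Efour} up to a factor of $4$. We remove this
factor by taking tensor powers, a device used for sumsets by Ruzsa \cite{Ruz}.

\begin{proof}[Proof of Theorem~\ref{T3}]
Assume (i), and put $\nu=\mu+\gamma+\delta$. We may suppose that $V_\mu$ and
$V_\nu$ are nonzero. Take $W$ as in Proposition~\ref{Sdegen}, and then $X$ as
in Proposition~\ref{Spl}. By \eqref{Ess} and \eqref{Esplit},
\[
\frac{m_V(\nu)}{m_V(\mu)}\le\frac{\dim R_{\gamma+\delta}X}{\dim X}
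=\frac{\dim R_\delta R_\gamma X}{\dim X}
\le\frac{4\,m_V(\mu+\gamma)\,m_V(\mu+\delta)}{m_V(\mu)^2}.
\]
We have thus shown, for every $(Q,\Phi,A,V)$ and every $\Phi$-split pair, that
\begin{equation}\label{Eweak}
m_V(\mu)\,m_V(\mu+\gamma+\delta)\le4\,m_V(\mu+\gamma)\,m_V(\mu+\delta).
\end{equation}

For $k\ge1$, let $\Phi_k\subset Q^k$ be the union of the copies of $\Phi$ in
the $k$ summands. Then $A^{\otimes k}$ is a $\Phi_k$-algebra, generated by the
copies of the $x_s$ in the $k$ factors. By Lemma~\ref{Sburn}, $V^{\otimes k}$
is a simple $Q^k$-graded module over it. The pair
$((\gamma,\dots,\gamma),(\delta,\dots,\delta))$ is $\Phi_k$-split, since a
subfamily can be chosen in each summand separately. Applying \eqref{Eweak} at
the weight $(\mu,\dots,\mu)$ gives
\[
\bigl(m_V(\mu)\,m_V(\mu+\gamma+\delta)\bigr)^k
\le4\bigl(m_V(\mu+\gamma)\,m_V(\mu+\delta)\bigr)^k.
\]
Taking $k$th roots and letting $k\to\infty$ proves (ii).

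Conversely, assume (ii), and let $\beta_1,\dots,\beta_r\in\Phi$ have sum
$\gamma+\delta$. Let $V$ be the exterior algebra on vectors $v_1,\dots,v_r$,
where $v_i$ has weight $\beta_i$. The algebra $\End V$ is generated by the
exterior multiplications by the $v_i$ and the dual contractions. These have
weights $\pm\beta_i$, and their anticommutators are scalars. Giving them
degree $1$ makes $\End V$ a $\Phi$-algebra, and $V$ is a simple graded module.
Since $m_V(0)$ and $m_V(\gamma+\delta)$ are positive, (ii) gives
$m_V(\gamma)>0$. This says that some subfamily of the $\beta_i$ has sum
$\gamma$.
\end{proof}

\section{Application to representation theory}\label{S5}

\subsection{}\label{Sroots}
From now on $\Phi$ is a root system and $Q$ is its root lattice. To apply
Theorem~\ref{T3}, we need to find $\Phi$-split pairs. The tools are classical:
K\"onig's edge colouring theorem, the Eulerian orientations of Petersen's
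$2$-factor theorem, and the rounding argument of Ewald and Wessels \cite{EW}.

\begin{prop}\hfill
\begin{enumerate}[\rm(i)]
\item If $\gamma\in Q^\flat$ and $a,b\ge1$ are integers, then
$(a\gamma,b\gamma)$ is $\Phi$-split.
\item In type $A_{n-1}$, if $\gamma,\delta\in\sum_{j\ne i}\Z_+(\eps_j-\eps_i)$
for some $i$, then $(\gamma,\delta)$ is $\Phi$-split.
\end{enumerate}
\end{prop}

\begin{proof}
Subfamilies can be chosen in each irreducible component separately, so we
assume that $\Phi$ is irreducible.

We start with a reduction in the classical types. There the roots are vectors
of $\Z^n$ of $\ell^1$-norm at most $2$. If two such vectors have entries of
opposite signs in some coordinate, then their sum again has norm at most $2$.
Given a family of roots, replace two such members by their sum as long as this
is possible, and discard zero vectors. We obtain a \emph{reduced} family. It
has the same sum, its members have norm $1$ or $2$, and no two of them have
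opposite signs in any coordinate. The sum of any subfamily of the reduced
family is the sum of a subfamily of the original one. So it is enough to treat
reduced families. In type $A$ the members of a reduced family have coordinate
sum zero, so they are still roots.

In the situation of (ii), only the $i$th coordinate of $\gamma+\delta$ can be
negative. A reduced family with this sum therefore consists of
$\gamma_j+\delta_j$ copies of $\eps_j-\eps_i$, for each $j\ne i$. Choosing
$\gamma_j$ of these copies for each $j$ proves (ii).

For (i), put $c=a+b$ and take a family with sum $c\gamma$. We use the following
fact.
\begin{itemize}
\item[$(*)$] The edges of a bipartite multigraph can be coloured with $c$
colours so that all colours occur equally often at each vertex whose degree is
divisible by $c$.
\end{itemize}
To see this, split each such vertex into vertices of degree $c$, and split the
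other vertices into vertices of degree $1$. By K\"onig's theorem, the new
bipartite multigraph has a proper edge colouring with $c$ colours, and this
colouring has the required property.

\emph{Type $A$.} Regard a member $\eps_j-\eps_k$ of the reduced family as an
edge joining $j$ and $k$. This gives a bipartite multigraph with parts
$\{j:\gamma_j>0\}$ and $\{k:\gamma_k<0\}$, in which each vertex $j$ has degree
$c|\gamma_j|$. In a colouring as in $(*)$, each colour class has sum $\gamma$.
The union of $a$ classes has sum $a\gamma$.

\emph{Types $B$, $C$, $D$.} After changing the signs of some coordinates, we
may assume that the reduced family lies in $\Z_+^n$. Put $\eps_0=0$. Each member
has the form $\eps_j+\eps_k$ with $0\le j,k\le n$, and we regard it as an edge
or loop joining $j$ and $k$. A vertex $j\ge1$ has degree $c\gamma_j$, which is
even. Hence the vertex $0$ has even degree too, and the edges can be oriented
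so that in-degree equals out-degree at every vertex. Replace each vertex $j$ by
two vertices $j'$ and $j''$, and each arrow $j\to k$ by an edge joining $j'$ and
$k''$. In the resulting bipartite multigraph, $j'$ and $j''$ have degree
$c\gamma_j/2$ for $j\ge1$, and this is divisible by $c$. In a colouring as in
$(*)$, each colour occurs $\gamma_j/2$ times at $j'$ and $\gamma_j/2$ times at
$j''$. So each colour class has sum $\gamma$, and we again take $a$ classes.

\emph{Exceptional types.} Write $r=|\Phi|$ and $\gamma=rD\beta$ with
$\beta\in Q$. Record the family of roots by its vector of multiplicities
$x\in\Z_+^\Phi$. Then $x/(cr)$ lies in the polyhedron
\[
\mathcal P=\Bigl\{y\in\R_+^\Phi:\sum_{\alpha}y_\alpha\alpha=D\beta\Bigr\}.
\]
The support of a vertex of $\mathcal P$ is a linearly independent set of roots
whose span contains $\beta$. By the definition of $D$, every vertex is therefore
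integral. The polyhedron $\mathcal P$ is the sum of the convex hull of its
vertices and a cone contained in $\R_+^\Phi$, and $\dim\mathcal P<r$. By
Carath\'eodory's theorem,
\[
x=\sum_{k=1}^rt_kv_k+z,\qquad t_k\in\R_+,\quad\sum_kt_k=cr,\quad
z\in\R_+^\Phi,
\]
for some vertices $v_k$, not necessarily distinct. Since
$\sum_k\lfloor t_k\rfloor\ge cr-r\ge ar$, there are integers $0\le s_k\le t_k$
with sum $ar$. The vector $\sum_ks_kv_k\in\Z_+^\Phi$ is at most $x$ in each
coordinate. It defines a subfamily with sum $arD\beta=a\gamma$.
\end{proof}

\begin{cor}
Let $V$ be a simple graded module over a $\Phi$-algebra. Then $m_V$ satisfies
the conclusion of Theorem~\ref{T2}, and in type $A_{n-1}$ it satisfies both
conclusions of Theorem~\ref{T1}.
\end{cor}

\begin{proof}
Let $\gamma\in Q^\flat$. By Theorem~\ref{T3} and part (i) of the proposition,
\[
m_V(\mu)\,m_V(\mu+(a+b)\gamma)\le m_V(\mu+a\gamma)\,m_V(\mu+b\gamma)
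\]
for all $\mu$ and all $a,b\ge1$. Hence the sequences $(m_V(\mu+k\gamma))_k$
have no internal zeros, and the case $a=b=1$ shows that they are log-concave.
The inequality of Theorem~\ref{T1}(ii) follows from Theorem~\ref{T3} and part
(ii) of the proposition.
\end{proof}

\subsection{}
By Corollary~\ref{Sroots}, it remains to realize each of our multiplicity
functions on a simple graded module over a $\Phi$-algebra. Let $\lie a$ be a
Lie algebra or superalgebra graded by $Q$, with $\lie a_\beta=0$ for
$\beta\notin\Phi\cup\{0\}$. Then $\bu(\lie a)$ is a $\Phi$-algebra: the
generators are a homogeneous basis of $\lie a$, with $d_s=1$ and $q_{st}=\pm1$.

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
The weights of a simple weight module lie in one coset of $Q$, so it is a
simple graded module over the $\Phi$-algebra $\bu(\lie g)$.

For $M(\lambda,J)$, let $\mathcal D$ be the Weyl algebra of polynomial
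differential operators on $\Sym(\lie u_J^-)$. It is generated by the
multiplications by root vectors and the corresponding partial derivatives.
These have weights in $\Phi$, and their commutators are scalars. Hence
$\mathcal D\otimes\bu(\lie m_J)$ is a $\Phi$-algebra. The $\mathcal D$-module
$\Sym(\lie u_J^-)$ is simple, and $\bu(\lie m_J)$ maps onto
$\End V_J(\lambda)$. So $\Sym(\lie u_J^-)\otimes V_J(\lambda)$ is a simple
graded module over $\mathcal D\otimes\bu(\lie m_J)$. By \eqref{Egvm}, it has
the same multiplicities as $M(\lambda,J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
(i) Let $G$ be the group. By Curtis's theorem \cite[II.3.15]{Jan}, a simple
$G$-module with restricted highest weight remains simple over
$\operatorname{Lie}(G)$. With its grading by the characters of a maximal torus,
it is a simple graded module over the $\Phi$-algebra
$\bu(\operatorname{Lie}(G))$.

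(ii) Use the $\Phi$-algebra $\bu(\lie g\otimes B)$.

(iii) The algebra $U_q(\lie g)$ is generated by the root vectors
$E_\alpha,F_\alpha$, of weights $\pm\alpha$, and by the $K_i^{\pm1}$, of weight
$0$. By \cite[Proposition~1.7]{DK}, these generators can be given degrees in a
lexicographically ordered monoid $\Z_+^k$ so that, for any two of them $x$ and
$y$, some $xy-q^{j}yx$ is a linear combination of words of total degree
strictly less than that of $xy$. Only finitely many strict inequalities in
$\Z_+^k$ are involved. They are all preserved by a linear form $\Z^k\to\Z$
whose coefficients are suitably ordered powers of a large integer. Applying
this form gives degrees $d_s\in\Z_+$ that satisfy \eqref{Ecomm}. So
$U_q(\lie g)$ is a $\Phi$-algebra.

(iv) The Yangian has generators $t_{ij}^{(r)}$, $r\ge1$, of weight
$\eps_i-\eps_j$. With $t_{ij}^{(0)}=\delta_{ij}$, the relations are
\cite[\S1.1]{Mol}
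\[
[t_{ij}^{(r)},t_{kl}^{(s)}]=\sum_{a=1}^{\min(r,s)}
\bigl(t_{kj}^{(a-1)}t_{il}^{(r+s-a)}-t_{kj}^{(r+s-a)}t_{il}^{(a-1)}\bigr).
\]
Giving $t_{ij}^{(r)}$ degree $r$ makes it a $\Phi$-algebra of type $A_{n-1}$.
In a finite-dimensional simple module, the joint eigenvectors of the
$t_{ii}^{(1)}$ span a nonzero submodule. So the module is graded by its
weights, and is a simple graded module.

(v) Both superalgebras are graded by the root system of type $A_{n-1}$. Let
$V$ be a simple weight supermodule, with parity involution $\sigma$. If $V$ is
a simple graded module when parity is forgotten, we are done. Otherwise, let
$V'$ be any proper nonzero $Q$-graded submodule. Both $V'\cap\sigma V'$ and
$V'+\sigma V'$ are sub-supermodules, so $V=V'\oplus\sigma V'$ and
$m_V=2m_{V'}$. As this holds for every such $V'$, each of them is a simple
graded module. The inequalities for $m_{V'}$ imply those for $m_V$.
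\end{proof}

\begin{proof}[Proof of Corollary~\ref{StypeA}]
We may assume that the right side is nonzero, so that $\mu-\nu\in Q$. The three
points then have the form $\mu+k\gamma$ for one $\gamma\in Q$ and integers $k$.
For $\kappa=\emptyset$, apply Theorem~\ref{T1}(i). In general, take $r$ large,
and consider the multiplicity space of the simple $\lie{gl}_r$-module of
highest weight $\kappa$ in the simple $\lie{gl}_{r+n}$-module of highest weight
$\lambda$. It is a simple $Y(\lie{gl}_n)$-module \cite[\S8.5]{Mol}, and its
weight multiplicities are the numbers $K_{\lambda/\kappa,\mu}$. Now apply
Theorem~\ref{T4}(iv).
\end{proof}

\begin{rem}
Coarser gradings can also be used. A cominuscule parabolic subalgebra gives a
grading $\lie g=\lie g_{-1}\oplus\lie g_0\oplus\lie g_1$, which makes
$\bu(\lie g)$ a $\Phi$-algebra of type $A_1$. So in every type, the dimensions
of the corresponding graded pieces of a finite-dimensional simple
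$\lie g$-module form a log-concave sequence.
\end{rem}

\subsection{}\label{Slimits}
We end with three comments on the scope of Theorem~\ref{T1}.

First, it is not a formal consequence of the Lorentzian property proved in
\cite{HMMS,KMS}. The polynomial $(x_1+x_2)^2(x_1+x_3)^2$ is Lorentzian, being a
product of linear forms with nonnegative coefficients. If we write it as
$\sum_\mu c_\mu x^\mu/\mu!$, then
$c_{(4,0,0)}\,c_{(0,2,2)}=24\cdot4>8^2=c_{(2,1,1)}^2$.

Second, the highest weight must be kept fixed: $K_{\lambda\mu}$ is not
log-concave in the pair $(\lambda,\mu)$. Take $\lambda=(2^r)$ and
$\mu=(1^{2r})$. Then $K_{\lambda\mu}$ is a Catalan number, so it is at most
$4^r$. Transposing shapes shows that $K_{2\lambda,2\mu}$ is the dimension of
the space of $SL_4$-invariants in $(\Lambda^2\C^4)^{\otimes2r}$. It therefore
equals $\int_{SU(4)}\chi^{2r}$, where $\chi$ is the character of
$\Lambda^2\C^4$. Since $\chi$ is real and $\max|\chi|=6$, the $r$th root of
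this integral tends to $36$. Hence
$K_{0,0}\,K_{2\lambda,2\mu}>K_{\lambda\mu}^2$ for large $r$.

Third, we do not know whether $Q^\flat$ can be replaced by $Q$ in
Theorem~\ref{T2} in types $D$ and $E$. In type $D_4$, the four roots
$\eps_1\pm\eps_3$, $\eps_2\pm\eps_4$ have sum $2(\eps_1+\eps_2)$, and no
subfamily has sum $\eps_1+\eps_2$. By Theorem~\ref{T3}, a proof would have to
use more about $\bu(\lie g)$ than the fact that it is a $\Phi$-algebra.

\end{document}
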